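\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\title{Statistics of the minimal matching in large multi-pointed maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the length $M_n$ of the shortest perfect matching of $n$ independent uniform points in the Brownian map. We prove that $M_n/n^{3/4}$ converges in $L^2$ to $4\,\Gamma(3/10)/(\sqrt{30\pi}\,\Gamma(4/5))$, and we compute the first two moments of $M_n$ for every even $n$. These results come from an exact solution of the matching problem on planar maps with exponential edge lengths. For any number of marked vertices, the whole law of the minimal length is determined by two loop equations coupled through a transport map. In particular, its mean is generated by the squared Wasserstein distance between the eigenvalue distributions of two one-matrix models.
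\end{abstract}

\maketitle

\section{Introduction}

Large planar maps, together with their scaling limit, the Brownian map \cite{LG13,Mi13}, are among the few random geometries whose metric statistics can be computed exactly. Explicit formulas exist for the distance between two random points \cite{AW,BDG} and for the distances between three points \cite{BG}, with analogues for maps with exponential edge lengths \cite{AB}. The three-point formula rests on Miermont's bijection \cite{Mi09}, which cuts a map with marked vertices into Vorono\"\i\ cells. Following a conjecture of Chapuy \cite{Ch}, Guitter used this bijection to obtain the laws of the volume \cite{G1} and of the perimeter \cite{G2} of the cells of two points. With more points, the method leads to sums over a rapidly growing family of diagrams (see for instance \cite{Su}), from which the regime of many points is hard to extract.

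Here we solve a problem which involves all the mutual distances of an arbitrary number of points. Let $D$ be the metric of the Brownian map of unit volume, normalized as the limit of $(9/(8N))^{1/4}$ times the graph distance in quadrangulations with $N$ faces. For $n$ even and independent uniform points $\xi_1,\dots,\xi_n$, the length of the \emph{minimal matching} is
\[
M_n=\min_{\text{pairings of }\{1,\dots,n\}}\ \sum_{\text{pairs }\{i,j\}}D(\xi_i,\xi_j).
\]
This quantity is tied to the growth of cells around the points: the dual problem is to pack balls around the points and nested moats around odd clusters of them \cite{EJ,JP}.

In a Euclidean cube of dimension $d\geq2$, the method of Beardwood, Halton and Hammersley \cite{BHH,St} shows that the minimal length is asymptotic to a constant times $n^{1-1/d}$, but no exact value of this constant is known. Exact results are available in mean-field models \cite{MP,Al,LW,NPS}. They also exist for the logarithmically divergent term of the planar bipartite problem with quadratic cost \cite{CLPS,AST}, which is governed by density fluctuations at large scales. We know of no earlier exact result for matchings in the Brownian map beyond $n=2$.

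We obtain three results.

\smallskip
\noindent(A) \emph{For many points, we have the convergence in $L^2$}
\begin{equation}\label{beta}
\frac{M_n}{n^{3/4}}\ \underset{n\to\infty}{\longrightarrow}\ \beta=\frac{4\,\Gamma(3/10)}{\sqrt{30\pi}\ \Gamma(4/5)}=1.0587\ldots
\end{equation}

\noindent(B) \emph{For fixed $n$, the first two moments are explicit.} Define $\cE(\tau,\mu)$ for $\tau,\mu\geq0$ by
\begin{equation}\label{defE}
\cE=z^2+u,\qquad \tau=z^5+\tfrac52\,u z^3,\qquad \mu=u^2\qquad(z,u\geq0).
\end{equation}
Then, for $0\leq\lambda<1$,
\begin{equation}\label{mean}
\sum_{n=2,4,\dots}\Gamma\!\left(n-\tfrac94\right)\EE[M_n]\frac{\lambda^n}{n!}
=\frac{2^{13/4}}{15\sqrt{3\pi}}\int_0^\infty\!\Big\{\big(\cE(\tau,1+\lambda)-\cE(\tau,1-\lambda)\big)^2-\frac{9\lambda^2}{4\tau^{4/5}}\Big\}d\tau .
\end{equation}
For example, $\EE[M_4]=\frac{91}{54}\EE[M_2]$. The second moments are given by \eqref{second}.

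\smallskip
\noindent(C) \emph{For finite planar maps with exponential edge lengths, arbitrary vertex degrees and any even number of marked vertices, the whole law of the minimal length is determined by the closed system \eqref{system}--\eqref{Gsol}.}

\smallskip
The structural input is Seb\H o's theorem on distances in graphs with negative edges \cite{Se}, a refinement of Edmonds' theory of blossoms \cite{Ed}. We show that, for exponential lengths, it yields an exact decomposition of maps which closes Tutte's equations. The resulting transport maps between eigenvalue distributions are familiar in free probability \cite{GS}. To our knowledge, their relation to matchings is new. The passage to the Brownian map relies on a theorem of Curien and Le Gall \cite{CLG}.

Section 2 introduces the generating functions and their loop equations. Section 3 describes the decomposition (Sections 3.1 and 3.2), deduces (C) (Section 3.3) and computes two moments for cubic maps (Section 3.4). Section 4 takes the scaling limit and proves (B). Section 5 analyzes the singularity of the scaling functions and proves (A). Section 6 gathers a few remarks, and Appendix A contains a sampling estimate.

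\section{Multi-pointed maps and minimal matchings}

\subsection{Generating functions}
Consider a planar map, with loops and multiple edges allowed, whose edges have independent exponential lengths $\ell_e$ of mean $1$. Let $T$ be a set of marked vertices of even cardinality, and let $m$ be the length of the minimal matching of $T$ for the resulting distance.

A \emph{join} is a set $J$ of edges whose vertices of odd degree are exactly those of $T$. Every join contains edge-disjoint paths pairing the vertices of $T$, and the sum modulo $2$ of the geodesics of a pairing is a join. Hence $m$ is the minimal total length $\ell(J)$ of a join \cite{EJ}.

We give a weight $g_d$ to each unmarked vertex of degree $d$ and a weight $h_d$ to each marked one, with $d$ at most some arbitrary bound. Let $\omega$ be the product of these weights. For $s\geq0$, the formal power series
\begin{equation}\label{defG}
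G(s)=\sum_{\text{maps}}\frac1{|\mathrm{Aut}|}\sum_{T}\omega\ \EE\big[m\,e^{-sm}\big]
\end{equation}
encodes the law of $m$ for any prescribed numbers of marked and unmarked vertices of each degree.

Given $J$, define the \emph{signed length} of an edge as $-\ell_e$ if $e\in J$ and $+\ell_e$ otherwise. We call the configuration \emph{conservative} if no cycle has negative signed length. Two joins differ by an edge-disjoint union of cycles, so a join is minimal if and only if it is conservative. Almost surely, there is exactly one such join.

We shall also need maps with a root vertex $o$ whose half-edges are numbered $1,\dots,k$ in cyclic order. To such a map with edge lengths and an arbitrary conservative set $J$, we assign the mass
\begin{equation}\label{mass}
\omega\ e^{-s\ell(J)}\prod_e e^{-\ell_e}d\ell_e .
\end{equation}
Here $o$ carries no weight, and the marked set $T$ consists of the other vertices of odd degree in $J$. For a word $W$ of length $k$ in two letters $x$ and $c$, let $\langle W\rangle$ be the total mass of the configurations whose $i$-th root half-edge is in $J$ exactly when the $i$-th letter of $W$ is $c$. The map without edges gives $\langle1\rangle=1$, and we extend the bracket linearly.

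In $\langle cc\rangle$, erasing $o$ leaves an oriented edge of $J$ whose length has density $\ell e^{-\ell}$. Summing over the choice of this oriented edge gives
\begin{equation}\label{Gcc}
\langle cc\rangle=2\,G(s).
\end{equation}

\subsection{Loop equations}
Set $p=x+c$ and $q=x-c$. Then $\langle p^k\rangle$ is the sum of $\omega\,\EE[e^{-sm}]$ over maps with root degree $k$ and over all sets $T$ of non-root vertices. Here $m$ is computed with no parity constraint at $o$. The degree of $o$ in $J$ has the parity of $|T|$, so $\langle q^k\rangle$ is the same sum with an additional sign $(-1)^{|T|}$.

Consider the first edge $e$ at the root. If it is a loop, it is not in $J$ and it splits the map into two independent rooted maps. Otherwise, $\partial m/\partial\ell_e=\mathbf 1_{e\in J}$ almost everywhere, and an integration by parts in $\ell_e$ gives
\[
\EE\big[(1+s\mathbf 1_{e\in J})\,e^{-sm}\big]=\EE\big[e^{-sm}|_{\ell_e=0}\big].
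\]
Setting $\ell_e=0$ amounts to contracting $e$. If its other endpoint has degree $d$, the root acquires degree $k+d-2$. We thus obtain, for $k\geq1$,
\begin{equation}\label{loop}
\begin{aligned}
\langle p^k\rangle+s\langle c\,p^{k-1}\rangle&=\sum_{i+j=k-2}\langle p^i\rangle\langle p^j\rangle+\sum_d(g_d+h_d)\langle p^{k+d-2}\rangle,\\
\langle q^k\rangle-s\langle c\,q^{k-1}\rangle&=\sum_{i+j=k-2}\langle q^i\rangle\langle q^j\rangle+\sum_d(g_d-h_d)\langle q^{k+d-2}\rangle.
\end{aligned}
\end{equation}
These equations are not closed. Even at $s=0$, they say nothing about the mixed term $\langle pq\rangle$ which enters \eqref{Gcc}.

\section{Computation of the generating function $G(s)$}

\subsection{Labels and level sets}
Take a rooted conservative configuration and view its edges as segments. Discarding a set of zero mass, we assume that the lengths are linearly independent over $\mathbb Q$. The \emph{label} $\psi(\xi)$ of a point $\xi$ is the minimal signed length of a self-avoiding path from $o$ to $\xi$.

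On an edge of signed length $w$, at signed position $t$, we have
\[
\psi=\min(\alpha+t,\ \alpha'+w-t),
\]
where $\alpha$ and $\alpha'$ are the minimal signed lengths of self-avoiding paths from $o$ to the two endpoints which do not use this edge. Thus $\psi$ is concave on each edge, with slopes $\pm1$. It is continuous at the vertices because cycles are nonnegative. By rational independence, no vertex other than $o$, and no maximum interior to an edge, has label $0$.

We use the following theorem of Seb\H o \cite{Se}. \emph{In a connected bipartite graph with signed lengths $\pm1$ and no negative cycle, consider a connected component of the subgraph induced by the vertices with $\psi\leq r$. Exactly one negative edge leaves this component if it does not contain $o$, and none if it does.}

In our setting, call a level $r$ regular if it is neither the label of a vertex nor the maximum of $\psi$ on an edge. The theorem then gives:
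\begin{itemize}
\item[(S)] For regular $r$, a component $Q$ of $\{\psi\leq r\}$ has exactly one boundary point on $J$ if $o\notin Q$, and none if $o\in Q$.
\end{itemize}
For rational lengths, this follows by subdividing every edge into an even number of segments of a common length. For our lengths it follows by approximation. Indeed, a small perturbation keeps all cycles positive, and it does not change which vertices and which whole edges lie below the regular level $r$.

Since the slopes are $\pm1$, the signed length of a self-avoiding path equals
\begin{equation}\label{coarea}
\int dr\sum_{Q}\big(n_Q^+-n_Q^-\big).
\end{equation}
The sum runs over the components of $\{\psi\leq r\}$, and $n_Q^-$ and $n_Q^+$ count the crossings of $\partial Q$ on $J$ and off $J$ respectively. By (S), a term is nonnegative if $o\in Q$ or if the number of crossings is even. In the remaining case it is at least $-1$, with equality only if there is a single crossing and it is on $J$.

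\subsection{Removing a negative edge from the root}
Let $e$ be an edge of $J$ at $o$. It is not a loop, and its labels are negative except at $o$. Let $B$ be the component of $\{\psi<0\}$ which contains its interior.

For $r<0$ close to $0$, the set $B_r=B\cap\{\psi\leq r\}$ is a component of $\{\psi\leq r\}$ with a boundary point on $e$. By (S), it has no other boundary point on $J$. Labels are positive near $o$ on the edges not in $J$, so $B$ reaches $o$ only through $e$. Its other boundary points $o_1,\dots,o_k$ are interior to edges not in $J$. We call $o,o_1,\dots,o_k$ the \emph{tips}. They have three properties.

\smallskip
(i) \emph{Each $o_i$ is joined to $o$, through $B$, by a path of signed length $0$.} Apply \eqref{coarea} to a minimizing path from $o$ to a point $\xi\in B$. The only terms which may be negative are those with $\xi\in Q$ and $\psi(\xi)<r<0$. As the total equals $\psi(\xi)$, almost all of them equal $-1$. The path therefore crosses $\partial B_r$ only once, on $e$, and so it stays in $B$. Hence labels in $B$ can be computed within $B$, and we let $\xi$ tend to $o_i$.

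(ii) \emph{A self-avoiding path through $B$ between two tips has nonnegative signed length.} Only levels $r<0$ contribute to \eqref{coarea}, and all the numbers of crossings are even.

(iii) \emph{The same holds for a self-avoiding path outside $B$ between two tips which meets no other tip.} One of its endpoints is some $o_i$. Preceding it by the path of (i) gives either a cycle or a self-avoiding path from $o$ to some $o_j$, and $\psi(o_j)=0$.

\smallskip
We now cut the configuration at the tips. The closure of $B$ becomes a \emph{bud}. By this we mean a planar map with edge lengths, an edge set $J$ and distinguished univalent vertices $o,o_1,\dots,o_k$ (with $k\geq0$) such that:
\begin{itemize}
\item[(B$_1$)] the edge at $o$ is in $J$ and the edges at the $o_i$ are not;
\item[(B$_2$)] the graph obtained by identifying all the tips is conservative;
\item[(B$_3$)] the labels computed within the bud vanish at the tips and are negative elsewhere.
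\end{itemize}
Collapsing the bud to a point turns the content of each of its faces into a rooted planar map. These maps are conservative by (iii). Suppose that the original root word is $UcV$, with the displayed letter standing for $e$. The face incident to $o$ then yields a map with root word $Ux^jV$, where $j$ is the number of tips $o_i$ in this face. Any other face $f$, containing $k_f$ tips, yields a map with root word $x^{k_f}$. Its first half-edge is chosen by a fixed rule depending only on the bud.

Conversely, fill the faces of an arbitrary bud with arbitrary conservative maps having these root words. A cycle of the resulting map, or a self-avoiding path from $o$ to $o_i$, splits at the tips into pieces. Each piece is a cycle either of the graph in (B$_2$) or of one of the inserted maps. The resulting map is therefore conservative and satisfies $\psi(o_i)\geq0$. By (B$_3$), its labels are negative on the bud away from the tips. The component $B$ is thus the bud we started from, and the decomposition is a bijection up to sets of zero mass.

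It remains to compare the masses. In a bud, the edge from a vertex $v$ to a tip $o_i$ has length $-\psi(v)$, which is a function of the lengths of the edges not ending at any $o_i$. We take the latter lengths as coordinates on buds. The lengths in the inserted maps are the remaining original lengths, translated by functions of these coordinates. This change of variables preserves Lebesgue measure. The total length and $\ell(J)$ are additive and $\omega$ is multiplicative, so the mass \eqref{mass} factorizes.

Let $C_j$ be the total mass of the buds with $j$ tips $o_i$ in the face incident to $o$, with a factor $\langle x^{k_f}\rangle$ for every other face $f$. We have proved that
\begin{equation}\label{key}
\langle U\,c\,V\rangle=\langle U\,C(x)\,V\rangle,\qquad C(x)=\sum_{j\geq0}C_j\,x^j,
\end{equation}
\emph{with the same series $C$ for all words $U$ and $V$}. A bud has at least one weighted vertex, so $C(x)$ is a power series in the weights with no term of order $0$. Its coefficients are polynomials in $x$ and are smooth in $s\geq0$.

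\subsection{A closed system}
Applying \eqref{key} to each letter $c$ in turn, we may replace $p$ by $x+C(x)$ and $q$ by $x-C(x)$ in any bracket. In other words, $q=\Theta(p)$ with $\Theta=(\mathrm{id}-C)\circ(\mathrm{id}+C)^{-1}$. For a polynomial $\phi(y)$, write
\[
\nu_+[\phi]=\langle\phi(p)\rangle,\qquad \nu_-[\phi]=\langle\phi(q)\rangle,\qquad \partial\phi(y,y')=\frac{\phi(y)-\phi(y')}{y-y'} .
\]
With $V_\pm'(y)=y-\sum_d(g_d\pm h_d)y^{d-1}$, equations \eqref{loop} and \eqref{Gcc} become
\begin{equation}\label{system}
\begin{gathered}
\nu_\pm\Big[\Big(V_\pm'(y)+\frac s2\big(y-\Theta^{\pm1}(y)\big)\Big)\phi(y)\Big]=(\nu_\pm\otimes\nu_\pm)[\partial\phi],\\
\nu_-[\phi]=\nu_+[\phi\circ\Theta],\qquad \nu_\pm[1]=1,
\end{gathered}
\end{equation}
where $\Theta^{-1}$ is the inverse for composition, and
\begin{equation}\label{Gsol}
G(s)=\frac18\,\nu_+\big[(y-\Theta(y))^2\big].
\end{equation}

\emph{The system \eqref{system} has only one solution in power series of the weights for which $\Theta$ has polynomial coefficients and equals the identity at order $0$.} Indeed, at order $0$, both $\nu_\pm$ are the semicircle law $\sigma$ on $[-2,2]$. Let $\delta_\pm$ and $\vartheta$ be the differences between two solutions for $\nu_\pm$ and $\Theta$, at a monomial of lowest degree where they differ. With $\mathcal N\phi(y)=y\phi(y)-2\int\partial\phi(y,y')\sigma(dy')$, the system gives
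\[
\delta_\pm[\mathcal N\phi]=\pm\frac s2\,\sigma[\vartheta\phi],\qquad \delta_-[\phi]-\delta_+[\phi]=\sigma[\vartheta\phi'].
\]
Hence $\sigma[\vartheta\,((\mathcal N\phi)'+s\phi)]=0$ for all $\phi$. The operator $\phi\mapsto(\mathcal N\phi)'+s\phi$ sends $y^k$ to $(k+1+s)y^k$ plus lower terms, so it is onto and $\vartheta=0$. Then $\delta_\pm$ vanish on constants and on the image of $\mathcal N$, which together span all polynomials. This proves (C).

\subsection{The first two moments for cubic maps}
From now on all vertices are trivalent, with $g_3=g$ and $h_3=h$. We write $G_1=G(0)$ and $G_2=-G'(0)$ for the generating functions of $\EE[m]$ and $\EE[m^2]$.

At $s=0$, the first line of \eqref{system} is the loop equation of the cubic matrix model with coupling $g\pm h$. Recall its solution \cite{BIPZ}. For $|g|<g_c=(12\sqrt3)^{-1/2}$, write
\[
g=\frac{b}{2R^{3/2}},\qquad R=\sqrt{1+2b^2},\qquad |b|<1 .
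\]
Define $P(t,g)$ for $0\leq t\leq1$ through an angle $0\leq\theta\leq\pi$ by
\begin{equation}\label{quantile}
P=\sqrt R\,\Big(\frac{R-1}{b}+2\cos\theta\Big),\qquad t=\frac2\pi\int_0^\theta(1-b\cos\theta')\sin^2\theta'\,d\theta' .
\end{equation}
The image $\nu$ of $dt$ under $P(\cdot,g)$ satisfies $2\,\mathrm{p.v.}\!\int\nu(dy')/(y-y')=y-gy^2$ on its support, which implies the loop equation.

At fixed $t$ we have $\partial_b\cos\theta=-\sin^2\theta/(3(1-b\cos\theta))$. The Taylor coefficients of $P(t,g)$ at $g=0$ are therefore polynomials in $P(t,0)$. By uniqueness, $\Theta$ is at $s=0$ the expansion of the monotone map sending $P(t,g+h)$ to $P(t,g-h)$. Thus
\begin{equation}\label{wass}
G_1=\frac18\int_0^1\big(P(t,g+h)-P(t,g-h)\big)^2dt ,
\end{equation}
which is one eighth of the squared Wasserstein distance between $\nu_+$ and $\nu_-$.

To compute $G_2$, let $f_\pm$ be primitives of $(y-\Theta^{\pm1}(y))/2$ taken at $s=0$. With suitable integration constants, the function $(y-y')^2/4-f_+(y)-f_-(y')$ and its derivative in $y'$ vanish on the graph of $\Theta|_{s=0}$. So \eqref{Gsol} gives
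\[
2G'(0)=\dot\nu_+[f_+]+\dot\nu_-[f_-],
\]
where the dot is the derivative in $s$ at $0$. Dropping the index $\pm$, the functional $\dot\nu$ is determined order by order by
\[
\dot\nu[V'\phi]+\nu[f'\phi]=2(\dot\nu\otimes\nu)[\partial\phi],\qquad\dot\nu[1]=0 .
\]
The solution is given by the classical two-loop formula \cite{AJM}. If $f=f_0+2\sum_{k\geq1}f_k\cos k\theta$ on the support of $\nu$, then $\dot\nu=-\pi^{-1}\sum_k kf_k\cos k\theta\,d\theta$. Indeed, the expansion $\log|y-y'|=\text{const}-2\sum_k\cos k\theta\cos k\theta'/k$ shows that this signed measure satisfies $2\,\mathrm{p.v.}\!\int\dot\nu(dy')/(y-y')=f'(y)$. It follows that
\[
-\dot\nu[f]=\sum_{k\geq1}kf_k^2=\frac1{2\pi^2}\iint_{[0,\pi]^2}\Lambda(\theta,\theta')\,df(\theta)\,df(\theta'),\qquad
\Lambda=\log\left|\frac{\sin\frac{\theta+\theta'}2}{\sin\frac{\theta-\theta'}2}\right| ,
\]
where we used $\Lambda=2\sum_k\sin k\theta\sin k\theta'/k$.

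Let $b_\pm$ and $R_\pm$ be the parameters of the coupling $g\pm h$. Let $D_\pm(\theta)$ be the value of $(P(t,g+h)-P(t,g-h))/(2h)$ when $t$ is given by \eqref{quantile} with $b=b_\pm$. We arrive at\footnote{At $g=0$, these formulas give $G_1=\frac59h^2+\frac{1148}{243}h^4+\cdots$ and $G_2=\frac{28}{27}h^2+\cdots$, in agreement with a direct computation over the cubic maps with two and four vertices.}
\begin{equation}\label{G12}
\begin{aligned}
G_1&=\frac{h^2}{\pi}\int_0^\pi D_+(\theta)^2\,(1-b_+\cos\theta)\sin^2\theta\,d\theta,\\
G_2&=\frac{h^2}{\pi^2}\sum_\pm R_\pm\iint_{[0,\pi]^2}\Lambda(\theta,\theta')\,D_\pm(\theta)D_\pm(\theta')\sin\theta\sin\theta'\,d\theta\,d\theta' .
\end{aligned}
\end{equation}
The right-hand sides are real analytic for $|g\pm h|<g_c$. On the left, the coefficient of $h^n$ converges for $|g|<g_c$, by \eqref{count} below and because $m$ is at most the total edge length. Hence \eqref{G12} holds, order by order in $h$, for all $0\leq g<g_c$.

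\section{Large maps in the scaling limit}

\subsection{Scaling functions}
In the notation of \eqref{defE}, set $Y=z^2+\frac32u$. Then $d\tau=5z^2Y\,dz$ at fixed $u$, while at fixed $\tau$
\begin{equation}\label{flow}
\partial_\mu\cE=\frac3{4Y},\qquad \partial_uY=\frac12+\frac{3u}{2Y}.
\end{equation}
For $u,v\geq0$, not both zero, introduce
\[
\Delta_{u,v}(z)=\cE\big(z^5+\tfrac52uz^3,v^2\big)-z^2-u,\qquad K_{u,v}(z)=\frac{\Delta_{u,v}(z)}{v^2-u^2},
\]
with $K_{u,u}=3/(4Y)$.

For $u,v>0$, these functions are jointly analytic in $u$, $v$ and $z\geq0$. Indeed, the first term of $\Delta$ is $z^2w^2+v$, where $w$ is the simple positive root of $z^2w^5+\frac52vw^3=z^2+\frac52u$. At large $\tau$, we have $\cE=\tau^{2/5}\chi(u\tau^{-2/5})$ with $\chi(y)=1+\frac34y^2+\cdots$ analytic at $0$. Hence, locally uniformly for $u+v\neq0$, including complex values,
\begin{equation}\label{tail}
K_{u,v}(z)=\frac3{4z^2}+O(z^{-4}),\qquad \partial_uK,\ \partial_vK=O(z^{-4})\qquad(z\to\infty).
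\end{equation}

Let $L(z,z')=\log|(z+z')/(z-z')|$, which satisfies $\int_0^\infty L(z,z')\,dz'/z'=\pi^2/2$, and set
\[
H(u,v)=\iint_{\mathbb R_+^2}L(z,z')\,\big\{K_{u,v}(z)K_{u,v}(z')-K_{1,1}(z)K_{1,1}(z')\big\}\,zz'\,dz\,dz' .
\]
With $u_\pm=\sqrt{\mu\mp\lambda}$, our two \emph{scaling functions} are
\begin{equation}\label{defF}
\begin{aligned}
\cF_1(\mu,\lambda)&=\int_0^\infty\Big\{5z^2\big(z^2+\tfrac32u_+\big)\Delta_{u_+,u_-}(z)^2-\tfrac{45}4\lambda^2\Big\}dz,\\
\cF_2(\mu,\lambda)&=\lambda^2\big(H(u_+,u_-)+H(u_-,u_+)\big).
\end{aligned}
\end{equation}
By \eqref{tail}, the integrals converge absolutely and are real analytic for $|\lambda|<\mu$. Since $\tau^{1/5}-z\to0$ at infinity, $\cF_1(1,\lambda)$ is the integral in \eqref{mean}.

We approach the critical point by setting
\[
g=g_c(1-\eta\mu),\qquad h=g_c\,\eta\lambda,\qquad \eta=\tfrac3{16}\epsilon^4 .
\]
Then $b_\pm=1-\frac34u_\pm\epsilon^2+O(\epsilon^4)$ and $h^2=\sqrt3\,\epsilon^8\lambda^2/1024$. We claim that, for suitable numbers $\gamma_1(\epsilon)$ and $\gamma_2(\epsilon)$, the expressions \eqref{G12} satisfy
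\begin{equation}\label{scaling}
\epsilon^{-9}G_1-\gamma_1(\epsilon)\lambda^2\to\frac{\sqrt3}{40\pi}\,\cF_1,\qquad
\epsilon^{-8}G_2-\gamma_2(\epsilon)\lambda^2\to\frac3{\pi^2}\,\cF_2
\end{equation}
as $\epsilon\to0$, uniformly for complex $(\mu,\lambda)$ near $(1,0)$.

To prove this, put $X=1-b\cos\theta$. Differentiating \eqref{quantile} at fixed $t$ gives
\begin{equation}\label{ode}
\partial_bX=\frac1{3b}\Big(2X-1-\frac{1-b^2}X\Big),\qquad
\partial_gP=\frac{2R^2}{3b^2}\Big(\frac{2R^2}X+2X-3R-1\Big).
\end{equation}
The quantity $D_\pm(\theta)$ is the average of $\partial_gP$ between the couplings $g-h$ and $g+h$, along the solution with $X=1-b_\pm\cos\theta$ at $b=b_\pm$.

Write $\theta=\epsilon z$, and denote by a superscript $\circ$ the values at $(\mu,\lambda)=(1,0)$. Then $X^\circ$ is comparable to $\epsilon^2(1+z^2)$, uniformly in $\theta$. The right-hand side of the first equation in \eqref{ode} is uniformly bounded as long as $|X-X^\circ|\leq\epsilon^2/4$. For $(\mu,\lambda)$ in a small enough fixed complex neighbourhood, $b$ varies by a small multiple of $\epsilon^2$, so this inequality persists. The second equation then yields
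\[
\epsilon^2D_\pm=O\big((1+z^2)^{-1}\big),\qquad \epsilon^2(D_\pm-D^\circ)=O\big((1+z^2)^{-2}\big).
\]
Moreover, with $X=\epsilon^2Y/2$, the first equation in \eqref{ode} tends to the second one in \eqref{flow}, and $\epsilon^2\partial_gP\to24/Y$. Therefore
\[
\epsilon^2D_\pm(\epsilon z)\to32\,K_{u_\pm,u_\mp}(z).
\]

We now subtract from $G_1/(\epsilon h^2)$ and $G_2/h^2$ their values at $(1,0)$. In the variable $z$, the first integrand is $O((1+z^2)^{-1})$. Since $0\leq\Lambda(\epsilon z,\epsilon z')\leq L(z,z')$, the second is bounded by a constant times $L(z,z')(1+z)^{-3}(1+z')^{-1}$ plus the symmetric term. Both bounds are integrable, and dominated convergence proves \eqref{scaling}.

\subsection{From cubic maps to the Brownian map}
There are $2^{2k+1}(3k)!!/((k+2)!\,k!!)$ rooted cubic planar maps with $N=2k$ vertices (see for instance \cite{AB}). Their number without a root, with weights $1/|\mathrm{Aut}|$, is thus
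\begin{equation}\label{count}
a_N\sim\frac8{\sqrt{3\pi}}\,N^{-7/2}g_c^{-N}\qquad(N\text{ even}).
\end{equation}
Let $m_{N,n}$ be the minimal length for $n$ distinct uniform vertices in such a random map. Appendix A deduces from \cite{CLG} that
\begin{equation}\label{law}
(24N)^{-1/4}\,m_{N,n}\ \underset{N\to\infty}{\longrightarrow}\ M_n\qquad\text{in distribution}.
\end{equation}

For $i=1,2$, $n+j\geq3$ and $g=g_c(1-\eta)$, we have
\[
\partial_g^j[h^n]G_i=\frac1{n!}\sum_Na_N\,\frac{N!}{(N-n-j)!}\,g^{N-n-j}\ \EE[m_{N,n}^i].
\]
Give $N$ the law proportional to the coefficient of the expectation in this sum. This law depends only on $\eta$ and $n+j$. By \eqref{count} and \eqref{law}, $\eta^{1/4}m_{N,n}$ converges in distribution to $(24A)^{1/4}M_n$, where $A$ is an independent Gamma variable of parameter $n+j-\frac52$. Convergence of its $i$-th moment to that of this limit is equivalent to
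\begin{equation}\label{abel}
(g_c\eta)^{n+j}\,\partial_g^j[h^n]G_i\ \sim\ \frac{4\cdot24^{i/4}}{\sqrt{3\pi}}\ \frac{\Gamma(n+j+\frac i4-\frac52)}{n!}\ \EE[M_n^i]\ \eta^{\frac52-\frac i4}.
\end{equation}

We first check \eqref{abel} for $n=i=2$. As a function of $\log z$, the quantity $zK_{u,u}(z)\,z$ is a translate of its value at $u=1$ by $\frac12\log u$, and it tends to $3/4$ at infinity. Integrating at fixed $z'/z$ gives $H(u,u)=-\frac{9\pi^2}{64}\log u$, hence $[\lambda^2]\cF_2=-\frac{9\pi^2}{64}\log\mu$. By \eqref{scaling}, relation \eqref{abel} therefore holds for $n=i=2$ and all $j\geq1$, provided that
\[
\EE[M_2^2]=\tfrac32\sqrt{2\pi}.
\]
This value is known. By rerooting invariance \cite{LG10}, $M_2$ has the law of the maximum of the Brownian snake, whose second moment was computed by Delmas \cite{De}.\footnote{In our normalization, the duration $a$ of the snake has density $(8\pi a^3)^{-1/2}$ under the excursion measure $\mathbb N$, and $\mathbb N(e^{-\mu a};\max>r)=3\sqrt{\mu/2}\,/\sinh^2((2\mu)^{1/4}r)$. Applying $-\partial_\mu$ and integrating against $2r\,dr$ gives $\EE[M_2^2]/(\sqrt{8\pi}\,\mu)=3/(4\mu)$.}

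Convergence in distribution together with convergence of the means implies that the nonnegative variables $\eta^{1/2}m_{N,2}^2$ are uniformly integrable, for each of our laws of $N$. Now $m_{N,n}$ is at most a sum of $n/2$ variables distributed as $m_{N,2}$. So $\eta^{1/2}m_{N,n}^2$ is uniformly integrable as well, and \eqref{abel} holds in all cases.

\subsection{Explicit expressions}
We compare \eqref{abel} with \eqref{scaling}, taking $j=0$ for $n\geq4$. For $n=2$ and $i=1$, we take $j=1$ and use the homogeneity $[\lambda^2]\cF_1\propto\mu^{1/4}$. This gives \eqref{mean} and
\begin{equation}\label{second}
\sum_{n=4,6,\dots}\Gamma(n-2)\,\EE[M_n^2]\,\frac{\lambda^n}{n!}=\frac{16\sqrt2}{3\pi^{3/2}}\ \cF_2(1,\lambda)
\end{equation}
near $\lambda=0$. The coefficients with $n\geq4$ are nonnegative and the right-hand sides are analytic on $[0,1)$. By Pringsheim's theorem, both identities hold on this whole interval, which proves (B).

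The coefficients are easy to extract. With $y=3u/(2Y)$, equation \eqref{flow} gives $\partial_\mu^k\cE=2^{-k}u^{1-2k}e_k(y)$, where
\[
e_1=y,\qquad e_{k+1}=(1-2k)\,e_k+\big(y-\tfrac13y^2-\tfrac23y^3\big)e_k' .
\]
The substitution $y=\cos^2\varphi$ then makes the integrals elementary. We find
\[
\EE[M_2]=\frac{3\sqrt\pi}{2^{5/4}\,\Gamma(3/4)},\qquad \frac{\EE[M_4]}{\EE[M_2]}=\frac{91}{54},\qquad \frac{\EE[M_6]}{\EE[M_2]}=\frac{48703}{21384},\qquad \EE[M_4^2]=\frac{2303}{576}\sqrt{2\pi}.
\]
The first value agrees with \cite{De}. It was not used above, so it provides a check of the constants.

\section{Many points: from scaling functions to the matching constant}

\subsection{The singularity at $\lambda=1$}
When $\mu=1$ and $\lambda\to1$, the pair $(u_+,u_-)$ tends to $(0,\sqrt2)$. Differentiating the integral in \eqref{mean} and using $\partial_\mu\cE\,d\tau=\frac{15}4z^2dz$, we get
\begin{equation}\label{dF}
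\partial_\lambda\cF_1=15\lambda\,\big(I(u_+,u_-)+I(u_-,u_+)\big),\qquad I(u,v)=\int_0^\infty\Big(z^2K_{u,v}(z)-\frac34\Big)dz .
\end{equation}
We thus need the behaviour of $I$ and $H$ near $(0,\sqrt2)$ and $(\sqrt2,0)$.

For $z>0$, let $\tilde z>0$ solve $\tilde z^5+\frac52v\tilde z^3=z^5+\frac52uz^3$. Then
\begin{equation}\label{dDelta}
\partial_u\Delta_{u,v}=\frac{z^3}{\tilde z\,(\tilde z^2+\frac32v)}-1,\qquad \partial_v\Delta_{u,v}=\frac{3v}{2\tilde z^2+3v}.
\end{equation}
These derivatives are continuous in $(u,v)$ up to $u=0$ and $v=0$. They are also uniformly bounded for bounded $z$: near $(\sqrt2,0)$ because $\tilde z\geq z$, and near $(0,\sqrt2)$ because $z^5=O(\tilde z^3)$. Together with \eqref{tail}, this shows that $I$ and $H$ are continuously differentiable up to both points.

By \eqref{dDelta}, $\partial_vI$ and $\partial_vH$ vanish at $(\sqrt2,0)$. At $(0,\sqrt2)$, write $\kappa=K_{0,\sqrt2}$ and $\Omega=\int_0^\infty\kappa(z)\,dz$. There \eqref{dDelta} reads $\partial_uK=\kappa'(z)/(2z)$, so that
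\begin{equation}\label{dIH}
\partial_uI=\frac12\int_0^\infty z\kappa'(z)\,dz=-\frac\Omega2,\qquad
\partial_uH=\iint L(z,z')\,\kappa'(z)\,z'\kappa(z')\,dz\,dz'=-\Omega^2 .
\end{equation}
For the last equality, set $\Phi(\rho)=\int_0^\infty\kappa(\rho z)\kappa(z)z\,dz$. Then $\Phi(1/\rho)=\rho^2\Phi(\rho)$ and $\int_0^\infty\Phi=\Omega^2$, and the double integral equals
\[
\int_0^\infty L(\rho,1)\,\Phi'(\rho)\,d\rho=\int_0^1\log\frac{1+\rho}{1-\rho}\ \big((1-\rho^2)\Phi(\rho)\big)'d\rho=-2\int_0^1\Phi=-\Omega^2 .
\]
Since $u_+=\sqrt{1-\lambda}$, equations \eqref{defF}, \eqref{dF} and \eqref{dIH} give, as $\lambda\to1$,
\begin{equation}\label{sing}
\partial_\lambda^2\cF_1(1,\lambda)\sim\frac{15\,\Omega}{4\sqrt{1-\lambda}},\qquad \partial_\lambda\cF_2(1,\lambda)\sim\frac{\Omega^2}{2\sqrt{1-\lambda}} .
\end{equation}

\subsection{The law of large numbers and the value of $\beta$}
Put $\beta=2^{9/4}\Omega/(\sqrt3\,\pi)$. Fix $i\in\{1,2\}$ and set $A_n=\EE[M_n^i]^{1/i}$ and $\alpha_n=A_n/n^{3/4}$. Inserting \eqref{sing} in \eqref{mean} and \eqref{second}, we find for \emph{both} values of $i$
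\[
\sum_{n\text{ even}}\frac{\alpha_n^i}{\sqrt n}\,\lambda^n\sim\frac{\sqrt\pi}2\,\frac{\beta^i}{\sqrt{1-\lambda}} .
\]
The Hardy--Littlewood--Karamata theorem for series with nonnegative terms gives
\begin{equation}\label{cesaro}
\sum_{k\leq n,\ k\text{ even}}\frac{\alpha_k^i}{\sqrt k}\sim\beta^i\sqrt n .
\end{equation}

Matching two groups of points separately shows that $A_{n+k}\leq A_n+A_k$. Averaging $A_n\leq A_k+A_{n-k}$ over even $k\in[n/4,3n/4]$ and using \eqref{cesaro}, we see that $\alpha_n$ is bounded. For small $\delta>0$, subadditivity then gives
\[
\alpha_k\geq\alpha_n-O(\delta^{3/4})\ \text{ on }[(1-\delta)n,n],\qquad \alpha_k\leq\alpha_n+O(\delta^{3/4})\ \text{ on }[n,(1+\delta)n].
\]
By \eqref{cesaro}, the average of $\alpha_k^i$ with weights $k^{-1/2}$ tends to $\beta^i$ on each of these two windows. Hence $\alpha_n\to\beta$. The first two moments of $M_n/n^{3/4}$ therefore tend to $\beta$ and $\beta^2$, which is convergence to $\beta$ in $L^2$.

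It remains to compute $\Omega$. By homogeneity,
\[
2^{1/4}\,\Omega=\int_0^\infty(1+\tilde z^2-z^2)\,dz,\qquad z=\tilde z^{3/5}\big(\tilde z^2+\tfrac52\big)^{1/5}.
\]
Up to a finite cutoff, this integral equals $z+\tilde z^2z-z^3/3-2\int_0^{\tilde z}y^{8/5}(y^2+\frac52)^{1/5}dy$. The first three terms expand at infinity in odd powers of $\tilde z$. The limit is thus the constant term in the expansion of the last one, which is an analytically continued Beta integral:
\[
2^{1/4}\,\Omega=-\Big(\frac52\Big)^{3/2}\,\frac{\Gamma(\frac{13}{10})\,\Gamma(-\frac32)}{\Gamma(-\frac15)}=\sqrt{\frac\pi{10}}\ \frac{\Gamma(3/10)}{\Gamma(4/5)} .
\]
This gives the value \eqref{beta} of $\beta$ and proves (A).

\section{Conclusion}
The minimal matching problem is exactly solvable on random planar maps, for any number of points. Exponential lengths and cubic maps were only tools for (A) and (B), which are properties of the Brownian map. They carry over to every family of maps converging to it as measured metric spaces. In quadrangulations with $N$ faces, for instance, the minimal matching of $n$ uniform vertices for the graph distance, divided by $(8N/9)^{1/4}n^{3/4}$, tends to $\beta$ in probability when first $N$ and then $n$ tend to infinity.

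The system \eqref{system} determines the law of $m$ order by order, but we solved it in closed form only to first order in $s$. Its scaling limit at fixed $s$ should describe the fluctuations and large deviations of $M_n$. It would also be interesting to treat higher genus, where the analysis of labels is unchanged but the faces of a bud can no longer be filled independently.

\appendix
\section{Proof of \eqref{law}}
The dual of a uniform rooted cubic map with $N$ vertices is a uniform rooted triangulation with $k=N/2+2$ vertices, with loops and multiple edges allowed. Curien and Le Gall \cite{CLG} prove the following two facts (see their Introduction and Appendix A1).
\begin{itemize}
\item The vertex set of the triangulation, with its uniform measure $\varpi$ and $(3/k)^{1/4}$ times the graph distance, converges in distribution to the Brownian map for the Gromov--Hausdorff--Prokhorov topology.
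\item The distance between two faces, for exponential lengths on the dual edges, is $2\sqrt3$ times the graph distance between vertices incident to them, up to an error which is uniformly $o(k^{1/4})$ in probability.
\end{itemize}
Note that $2\sqrt3\,(k/3)^{1/4}\sim(24N)^{1/4}$, and that the minimal length is a continuous function of the mutual distances. Also, $n$ independent uniform faces are distinct with probability tending to $1$. Let $\varpi'$ be the law of the vertex at a uniform corner. It is therefore enough to show that the Prokhorov distance between $\varpi'$ and $\varpi$, at scale $k^{1/4}$, tends to $0$ in probability.

Fix $\delta>0$ and let $r=\delta k^{1/4}$. The maximal number $\Pi$ of vertices at mutual distances larger than $r$ is tight, by the first fact. Given a nonempty vertex set $U$, let $F$ be the set of faces incident to $U$ and $S_0$ the set of their vertices. Consider the components of the graph with $S_0$ removed, and let $S$ be the union of $S_0$ and of those which stay within distance $r$ of $S_0$. Each remaining component contains a vertex at distance more than $r$ from $S_0$, so there are at most $\Pi$ of them.

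Suppose that the subgraph induced by $S$ has $e$ edges and cuts the sphere into $f$ regions. A region which contains no vertex is a single triangle, so $2e\geq3(f-\Pi)$. Euler's relation gives $f\geq e-|S|+2$, whence $e\leq3|S|+3\Pi$. Since $3|F|\leq2e$, we obtain
\[
\varpi'(U)\leq\frac{|F|}N\leq\frac{|S|+\Pi}{k-2}=\varpi(S)+o(1)
\]
in probability, uniformly in $U$. As $S$ lies within distance $r+1$ of $U$ and $\delta$ is arbitrary, the claim follows.

\end{document}
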